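\documentclass[reqno,letterpaper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

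\begin{document}

\title{Fluctuations around the Brown measure for arbitrary polynomials in Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_d$ be independent $N\times N$ GUE matrices and let $P$ be a polynomial in noncommuting variables, with scalar or matrix coefficients. We determine the fluctuations of the eigenvalues of the non-normal matrix $P(X_1,\dots,X_d)$. For every real $f\in C^2_c(\C)$, the sum of $f$ over the eigenvalues, centered but not normalized, converges to a Gaussian random variable. Nothing is assumed about $P$, about the Brown measure of its free limit, or about the position of the support of $f$. The covariance is given by a kernel of the form
\[
-\log\Big|\det\Big(1-\sum_{i=1}^d K_i(z)\otimes\overline{K_i(w)}\Big)\Big|,
\]
where the matrices $K_i(z)$ are computed from algebraic equations. Near almost every point of the support of the Brown measure, the limit is, on small scales, a multiple of the Gaussian free field. The proof follows resolvents along the characteristics of a matrix-valued Hamilton--Jacobi equation.
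\end{abstract}

\tableofcontents

\section{Introduction}

Ginibre \cite{Gin} proved that the eigenvalues of a large matrix with independent complex Gaussian entries fill a disk uniformly. Rider and Vir\'ag \cite{RV} found the next term: a smooth linear statistic of these eigenvalues has Gaussian fluctuations of order one, and inside the disk the fluctuations form the Gaussian free field. The first theorem has recently been extended to all polynomials in Gaussian matrices. In this paper we extend the second.

For a non-normal matrix model, the expected limit of the eigenvalue distribution is the Brown measure \cite{Brown} of the free limit. Driver, Hall and Kemp \cite{DHK} and Ho and Zhong \cite{HZ} computed this measure for free Brownian motions by solving a Hamilton--Jacobi equation for a regularized log-determinant. Convergence of the eigenvalues of the multiplicative Brownian motion was proved in \cite{BCKP}. For polynomials, convergence was conjectured by Belinschi, \'Sniady and Speicher \cite{BSS}. It was proved by Cook, Guionnet and Husson \cite{CGH} for quadratic polynomials in Ginibre matrices, by Han \cite{Han1} in every degree, and by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} for every polynomial in GUE matrices. Han \cite{Han2} also treats non-Gaussian entries.

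Much less is known about fluctuations. Traces of polynomials satisfy a central limit theorem \cite{CD,Gui}, and this covers self-adjoint models and holomorphic test functions. It gives no information on a test function supported inside a two-dimensional spectrum. For such functions, central limit theorems are known for particular models, among them matrices with i.i.d.\ entries \cite{CES}, random normal matrices \cite{AHM}, products of independent matrices \cite{KOV}, and the matrix Ornstein--Uhlenbeck process \cite{BCH}. These proofs use independence of the entries, a determinantal structure, or a comparison with a determinantal ensemble. A general polynomial offers none of these. To our knowledge, even the boundedness of the variance was open for general polynomials of degree two.

\subsection{Main Result}

Let $X=(X_1,\dots,X_d)$ be independent $N\times N$ GUE matrices with entries of variance $1/N$, and let $x=(x_1,\dots,x_d)$ be a free semicircular family. Let $P$ be a polynomial in $d$ noncommuting variables with coefficients in $M_r(\C)$. A Ginibre matrix is a linear combination of two GUE matrices, so polynomials in Ginibre matrices and their adjoints are included. Denote the eigenvalues of $P(X)$ by $\lambda_1,\dots,\lambda_{rN}$, and put $F_z=\log|\det(P(X)-z)|^2$. For $f\in C_c^2(\C)$,
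\begin{equation}\label{eq:girko}
\cN(f):=\sum_{k=1}^{rN}f(\lambda_k)=\frac1{4\pi}\int\Delta f(z)\,F_z\,d^2z .
\end{equation}

We now describe the covariance; the details are in Section \ref{sec:kernel}. The determinant factors as
\begin{equation}\label{eq:factor}
\det(P(X)-z)=\det(P(0)-z)^N\prod_{j}\det\Big(1-\sum_{i}a^j_i(z)\otimes X_i\Big),
\end{equation}
where each tuple $a^j(z)$ is algebraic in $z$ and generates a full matrix algebra. To a factor $a=a^j(z)$ we associate the Hermitian matrices
\begin{equation}\label{eq:herm}
A_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad A_i=\begin{pmatrix}0&a_i\\a_i^*&0\end{pmatrix},
\end{equation}
and the equation
\begin{equation}\label{eq:dyson0}
M^{-1}=A_0-\sum_iA_iMA_i .
\end{equation}
For almost every $z$, this equation has a solution of one of two types, called bulk and exterior (Definition \ref{def:types}). Let $K_i(z)$ be the direct sum over the factors of the matrices $MA_i$, and set
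\begin{equation}\label{eq:kernel}
\cC_P(z,w)=-\log\Big|\det\Big(1-\sum_iK_i(z)\otimes\overline{K_i(w)}\Big)\Big| .
\end{equation}

\begin{theorem}\label{thm:main}
For every polynomial $P$, the following statements hold.
\begin{enumerate}
\item The kernel $\cC_P$ is locally integrable on $\C^2$.
\item For every real $f\in C_c^2(\C)$, the random variable $\cN(f)-\E\cN(f)$ converges in distribution, as $N\to\infty$, to a centered Gaussian of variance
\[
\cV_P(f)=\frac1{16\pi^2}\iint\Delta f(z)\,\Delta f(w)\,\cC_P(z,w)\,d^2z\,d^2w .
\]
Moreover, $\Var\cN(f)\to\cV_P(f)$.
\item For almost every $z_0$ there is an integer $m\ge0$ such that $\cC_P(z,w)+m\log|z-w|^2$ is real analytic near $(z_0,z_0)$. Consequently
\[
\lim_{\varrho\downarrow0}\cV_P\Big(f\Big(\frac{\cdot-z_0}{\varrho}\Big)\Big)=\frac m{4\pi}\int|\nabla f|^2\,d^2z .
\]
At almost every point of the support of the Brown measure of $P(x)$ we have $m\ge1$, with equality if \eqref{eq:factor} has a single factor.
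\end{enumerate}
\end{theorem}

The Brown measure may have atoms or singular parts, and the support of $f$ may meet them or cross the edge of the spectrum. The variance $\cV_P(f)$ is allowed to be zero. Applying the theorem to a direct sum of polynomials, shifted so that their spectra are disjoint, gives joint convergence for several polynomials in the same matrices.

\subsection{Additive and Multiplicative Cases}

Let $Z$ be an $rN\times rN$ Ginibre matrix, and let $X_0=y\otimes1$ for a normal matrix $y\in M_r(\C)$ with eigenvalue distribution $\mu$. Then $X_0+\sqrt tZ$ is a polynomial of the above kind. Let $\varepsilon_0(z)>0$ solve
\begin{equation}\label{eq:eps0}
\int\frac{d\mu(u)}{|z-u|^2+\varepsilon_0(z)}=\frac1t,
\end{equation}
and put $\varepsilon_0(z)=0$ if there is no positive solution. For self-adjoint $y$, this is the initial condition of the characteristic used in \cite{HZ}. With $h_z(u)=|z-u|^2+\varepsilon_0(z)$, the kernel is
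\begin{equation}\label{eq:example}
\cC_P(z,w)=-\log\Bigg[\bigg|1-t\int\frac{(z-u)\overline{(w-u)}}{h_z(u)h_w(u)}\,d\mu(u)\bigg|^2-\varepsilon_0(z)\varepsilon_0(w)\bigg(t\int\frac{d\mu(u)}{h_z(u)h_w(u)}\bigg)^2\Bigg].
\end{equation}
For $y=0$ and $t=1$ this equals $-\log|z-w|^2$ in the unit disk, as in \cite{RV}.

The theorem also applies to the Gaussian random walks $X_0\prod_{l=1}^k(1+\sqrt{t/k}\,Z_l)$, which approximate the Brownian motion on the general linear group \cite{DHHKNNP}. The Brownian motion itself is not a polynomial and is not treated here. Nor do we treat non-Gaussian entries, or deterministic matrices other than those of the form $y\otimes1$.

\subsection{Strategy of the Proof}

We run the GUE matrices as Brownian motions and follow the resolvent along a characteristic until a time slightly more than $1/N$ before the end. This writes $F_z$ as a martingale, whose covariance can be computed, plus a remainder that depends on the smallest singular values of $P(X)-z$. The remainder has fluctuations of order at least one at each point. It disappears only after integration in $z$, for two reasons. The noise in the last short time interval acts almost independently at different points, and the earlier noise hardly affects the remainder at all. These estimates fail near an exceptional curve in the $z$-plane. There we use a separate variance bound of size $N^{o(1)}$, which needs no stability of the Dyson equation.

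Several ideas come from earlier work. Random characteristics along which the resolvent is a martingale appear in \cite{vSW}. The separation of scales in \eqref{eq:girko} and the use of two resolvents along characteristics follow \cite{CES,CES2}, and the Gaussian field is extracted from a martingale in \cite{BCH}. The smallness of overlaps between left and right singular vectors is an instance of the eigenstate thermalization studied in \cite{CEHS}. The factorization \eqref{eq:factor} belongs to the theory of free loci \cite{HKV}. For smooth statistics of block Gaussian matrices the covariance was found in \cite{DMB}; see \cite{JRR} for related Szeg\H o theorems.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:kernel} constructs the kernel and proves Points 1 and 3 of Theorem \ref{thm:main}. Section \ref{sec:apriori} proves the variance bound, and Section \ref{sec:char} studies pairs of resolvents. Section \ref{sec:clt} proves Point 2 and formula \eqref{eq:example}.

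\section{Preliminaries}\label{sec:prelim}

\subsection{Block Matrices and the Dyson Equation}

We regard $Y\in M_{n\times n'}(\C)\otimes M_N(\C)$ as a block matrix, with $n,n'$ bounded, and identify a small matrix $\Gamma$ with $\Gamma\otimes1$. We write $\tr_NY\in M_{n\times n'}(\C)$ for the matrix of normalized traces of the blocks. When $n=n'$, we write $\Tr_nY\in M_N(\C)$ for the sum of the diagonal blocks, and $\langle Y\rangle=\Tr(\tr_NY)$. The operator norm is $\|Y\|$, and $\|Y\|_2=\langle Y^*Y\rangle^{1/2}$. Note that
\[
\Tr_n(\Gamma Y)=\Tr_n(Y\Gamma),\qquad \|\Tr_nY\|_2\le\sqrt n\,\|Y\|_2,\qquad\|\tr_NY\|\le\|Y\|_2 .
\]

Given Hermitian $A_1,\dots,A_d\in M_n(\C)$, put $H(X)=\sum A_i\otimes X_i$ and $\cS[\Gamma]=\sum A_i\Gamma A_i$. If $B=\im b>0$, the resolvent $G=(b-H(X))^{-1}$ satisfies
\begin{equation}\label{eq:ward}
-\im G=GBG^*=G^*BG,\qquad\|B^{1/2}GB^{1/2}\|\le1 .
\end{equation}
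The free analogue $M(b)=(\mathrm{id}\otimes\tau)(b-H(x))^{-1}$ is the unique solution with $\im M<0$ of the Dyson equation $M^{-1}=b-\cS[M]$; see \cite{HRS}. The function $\phi(b)=(\Tr\otimes\tau)\log|b-H(x)|$ has differential $\re\Tr(M\,db)$, and
\begin{equation}\label{eq:phi}
\phi(b)=-\log|\det M|+\tfrac12\re\Tr(M\cS[M]).
\end{equation}
Indeed, the two sides have the same differential and agree asymptotically as $b\to i\infty$. Formulas of this type are studied in \cite{MaiS,Kar}.

The matrices \eqref{eq:herm} anticommute with $\Sigma=1\oplus(-1)$. We call $b$ \emph{chiral} if $b^*=-\Sigma b\Sigma$. This means that $\re b$ is block off-diagonal and $\im b$ is block diagonal. If $b$ is chiral, so are $\cS[b]$, $M(b)$ and $G$, and $\Tr(GH(Y))$ is real for Hermitian $Y$.

\subsection{Matrix Brownian Motions}

Let $X_i(t)$ be independent Hermitian Brownian motions such that $X_i(t)/\sqrt t$ is GUE. Let $(\cF_t)$ be their filtration, $\E_t=\E[\,\cdot\,|\cF_t]$ and $H_t=H(X(t))$. For a differentiable adapted path $b_t$, put $G_t=(b_t-H_t)^{-1}$ and $m_t=\tr_NG_t$. It\^o's formula gives
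\begin{align}
dG&=G\,dH\,G+G\big(\cS[m]-\dot b\big)G\,dt,\label{eq:itoG}\\
d\log\det(b-H)&=-\Tr(G\,dH)+N\Tr\big(m\dot b-\tfrac12m\cS[m]\big)\,dt.\label{eq:itodet}
\end{align}
The drift in \eqref{eq:itodet} is that of a Hamilton--Jacobi equation with characteristics $\dot b=\cS[m]$. The quadratic variation of $\Tr(Y\,dH)$ is $\sum_i\|\Tr_n(A_iY)\|_2^2\,dt$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-C})$ for every $C$, uniformly in the parameters. A continuous martingale whose quadratic variation is w.o.p.\ at most $q^2$ is w.o.p.\ at most $q\log N$. All our processes have coefficients bounded by a power of $N$. Hence an estimate that holds w.o.p.\ at each time holds w.o.p.\ at all times, by a union bound over a fine grid, and exceptional events are negligible in expectations.

We will use the following case of \cite[Theorem 2.10]{BBvH}. If $b$ is Hermitian, then w.o.p.\ the spectrum of $b-H(X)$ lies within distance
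\begin{equation}\label{eq:bbvh}
C\sum_i\|A_i\|\,N^{-1/4}\log N
\end{equation}
of the spectrum of $b-H(x)$.

\subsection{Semialgebraic Sets}

We use the following standard facts \cite{BCR}. Sets defined by first-order formulas from semialgebraic sets are semialgebraic, and one can choose a point semialgebraically in each nonempty fiber of a semialgebraic family. A semialgebraic set without interior is a null set. A semialgebraic function is real analytic off a closed null set. In one variable it is, near $0$ or $\infty$, zero or asymptotic to a multiple of a power. Finally, a continuous semialgebraic function $g\ge0$ on a compact semialgebraic set satisfies \L ojasiewicz's inequality $\operatorname{dist}(y,g^{-1}(0))\le Cg(y)^c$ if it has a zero.

\begin{lemma}\label{lem:sa}
Let $Y\subset\R^k$ be bounded and semialgebraic.
\begin{enumerate}
\item If $h:Y\to[0,\infty)$ is semialgebraic, then $|\{h>\Lambda\}|\le C\Lambda^{-c}$ for some $C,c>0$.
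\item If $h:Y\times(0,\frac12)\to[0,\infty)$ is semialgebraic and $p\in\mathbb N$, there is $C$ such that $|\{y:h(y,\delta)>\delta^{-C}\}|\le\delta^p$ for all small $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho(\delta,\Lambda)$ be the supremum of the radii of the balls contained in $\{y:h(y,\delta)>\Lambda\}$. This set lies within distance $\varrho$ of its boundary, which is contained in an algebraic hypersurface of bounded degree. Its volume is therefore at most $C\varrho$ by \cite{Won}. The function $\varrho$ is semialgebraic, and it decreases to $0$ as $\Lambda\to\infty$ because $h$ is finite. Now use the power behavior of $\Lambda\mapsto\varrho$ for Point 1, and of $\delta\mapsto\inf\{\Lambda:\varrho(\delta,\Lambda)\le\delta^{p+1}\}$ for Point 2.
\end{proof}

\section{The Covariance Kernel}\label{sec:kernel}

\subsection{The Irreducible Factors}

Repeated use of the identity $\det(p+qq')=\det\left(\begin{smallmatrix}p&-q\\q'&1\end{smallmatrix}\right)$ produces matrices $c_0,\dots,c_d,e$ such that
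\begin{equation}\label{eq:lin}
L_z(Y)=c_0-ze-\sum_ic_i\otimes Y_i\quad\text{satisfies}\quad\det L_z(Y)=\det(P(Y)-z)
\end{equation}
for all $N$ and all $Y\in M_N(\C)^d$. The same Schur complements show that $L_z(x)$ is invertible exactly when $P(x)-z$ is.

Over the algebraic closure of $\C(z)$, conjugate the tuple $\big((c_0-ze)^{-1}c_i\big)_i$ to block triangular form, with diagonal blocks having no nontrivial invariant subspace. Discard the $1\times1$ blocks that are zero, arrange that similar blocks are equal, and call the remaining blocks $a^j$. By Burnside's theorem each $a^j$ is \emph{irreducible}: its words $a_{\mathbf i}=a_{i_1}\cdots a_{i_p}$, $p\ge1$, span the full matrix algebra. We choose branches of all the algebraic functions involved on the complement of finitely many parallel half-lines. There they are holomorphic and semialgebraic, the blocks remain irreducible, and \eqref{eq:factor} holds. We write $a\cong a'$ for similar tuples and $a^*=(a_1^*,\dots,a_d^*)$.

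\begin{lemma}\label{lem:coprime}
For each $j$, some function $z\mapsto\Tr a^j_{\mathbf i}(z)$ is nonconstant. For all $j,l$, the following sets are null:
\[
\{(z,w):a^j(z)\cong a^l(w)\text{ or }a^j(z)\cong a^l(w)^*\},\qquad\{z:a^j(z)\cong a^l(z)^*\}.
\]
\end{lemma}

\begin{proof}
Suppose that all these traces are constant. Expanding the logarithm shows that $\det(1-\sum a^j_i(z)\otimes Y_i)$ does not depend on $z$. Choose a word $\mathbf i$ of length $p$ with nonzero trace, and let $Y_i$ be the sum of the $p\times p$ matrix units $E_{k,k+1}$ over those $k\in\mathbb Z/p\mathbb Z$ with $i_k=i$. Then $\Tr(\sum a_i^j\otimes Y_i)^p=p\Tr a^j_{\mathbf i}\neq0$, so the determinant vanishes at a multiple $Y'$ of $Y$. By \eqref{eq:factor}, $P(Y')$ has infinitely many eigenvalues, which is absurd.

It follows that the first set is countable for each fixed $w$. If the second set had interior, every trace would be both holomorphic and antiholomorphic there, hence constant.
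\end{proof}

\subsection{Solving the Dyson Equation}

The next lemma is the familiar equality case for transfer operators; compare \cite{FNW}.

\begin{lemma}\label{lem:equal}
Let $K,K'$ be tuples with $\sum K_iWK_i^*\le W$ and $\sum K'_iW'K_i'^*\le W'$, where $W,W'>0$. Then $\cT[\Gamma]=\sum K_i\Gamma K_i'^*$ is a contraction for the norm $\|W^{-1/2}\Gamma W'^{-1/2}\|$. If $1$ is an eigenvalue of $\cT$, then $K^*$ and $K'^*$ have similar restrictions to nonzero invariant subspaces.
\end{lemma}

\begin{proof}
After similarities, $W=1$ and $W'=1$. The first claim is the Cauchy--Schwarz inequality. Suppose that $\cT[\Gamma]=\Gamma$ and $\|\Gamma\|=1$, and let $v$ be a unit vector in $\ker(1-\Gamma^*\Gamma)$. Then $1=\sum_i(K_i^*\Gamma v)^*\,\Gamma K_i'^*v$. Equality in Cauchy--Schwarz gives
\begin{equation}\label{eq:intertwine}
K_i^*\Gamma v=\Gamma K_i'^*v,\qquad K_i'^*v\in\ker(1-\Gamma^*\Gamma).\qedhere
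\end{equation}
\end{proof}

Let $a$ be an irreducible tuple, let $M$ solve \eqref{eq:dyson0}, and put $K_i=MA_i$. Then $MA_0=1+\sum K_l^2$, so
\begin{equation}\label{eq:recover}
a_i^*\oplus a_i=A_0^{-1}A_i=\Big(1+\sum_lK_l^2\Big)^{-1}K_i .
\end{equation}
Thus every subspace invariant under $K$ is invariant under $a^*\oplus a$, and likewise for the adjoints.

\begin{definition}\label{def:types}
Let $M$ be a chiral solution of \eqref{eq:dyson0}, and let $V=-\im M$. We call $M$ a \emph{bulk} solution if $V>0$. We call it an \emph{exterior} solution if $V=0$ and the map $\Gamma\mapsto\sum K_i\Gamma K_i^*$ has spectral radius less than $1$.
\end{definition}

In both cases there is $W>0$ with $\sum K_iWK_i^*\le W$. For a bulk solution, $B:=\cS[V]=\im M^{-1}$ is positive and
\begin{equation}\label{eq:perron}
V=MBM^*=M^*BM,
\end{equation}
so we take $W=V$. For an exterior solution we take $W=\sum K_{\mathbf i}K_{\mathbf i}^*$, summed over all words including the empty one.

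\begin{lemma}\label{lem:bounded}
Let $a$ be irreducible. As $\eta\downarrow0$, the matrix $M(A_0+i\eta)$ converges to a chiral solution of \eqref{eq:dyson0}. Either $V>0$ or $V=0$, and there is a block diagonal $W>0$ with $\sum K_iWK_i^*\le W$.
\end{lemma}

\begin{proof}
Let $b=A_0+i\eta$ with $\eta\le1$, and for the moment let $M=M(b)$, $V=-\im M=V_1\oplus V_2$ and $B=\im M^{-1}=\eta+\cS[V]$. Since $V=MBM^*$, the matrix $U=V^{-1/2}MB^{1/2}$ is unitary. The matrices $\alpha_i=B^{-1/2}A_iV^{1/2}$ are contractions. By the Dyson equation,
\[
\alpha_0:=B^{-1/2}bV^{1/2}=U^{-1}+\sum_i\alpha_iU\alpha_i
\]
is bounded uniformly in $\eta$. So is $\Tr(M\cS[M])=\sum\Tr(U\alpha_i)^2$. As $\phi(b)$ is bounded above, \eqref{eq:phi} bounds $|\det M|$ from below. Since $|\det\alpha_0|=|\det b\,\det M|$, the inverse of $\alpha_0$ is bounded too.

Hence $\alpha_0^{-1}\alpha_i=V^{-1/2}b^{-1}A_iV^{1/2}$ is bounded. Its diagonal blocks show that $V_1^{-1/2}a_i^*V_1^{1/2}$ and $V_2^{-1/2}a_iV_2^{1/2}$ are bounded. By irreducibility, $V_k^{-1/2}\Gamma V_k^{1/2}$ is bounded for each fixed $\Gamma$, so $V_1$ and $V_2$ have bounded condition numbers. With $L=1-\sum a_i\otimes x_i$, the traces of $V_1$ and $V_2$ are those of $\eta(LL^*+\eta^2)^{-1}$ and $\eta(L^*L+\eta^2)^{-1}$, which are equal. Thus $V$ has bounded condition number, and $M=V^{1/2}U\alpha_0V^{-1/2}b^{-1}$ is bounded with bounded inverse.

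Being bounded and semialgebraic in $\eta$, both $M$ and $V/\Tr V$ converge. We take for $W$ the limit of $V/\Tr V$ and pass to the limit in $V\ge M\cS[V]M^*$.
\end{proof}

\begin{proposition}\label{prop:regimes}
For each $j$ and almost every $z$, the tuple $a^j(z)$ has a bulk or an exterior solution.
\end{proposition}

\begin{proof}
Take the solution from Lemma \ref{lem:bounded}. We must show that the semialgebraic set where $V=0$ and the spectral radius equals $1$ has no interior. Suppose it contains a disk. There $M=\left(\begin{smallmatrix}0&R^*\\R&0\end{smallmatrix}\right)$, $K_i=R^*a_i^*\oplus Ra_i$, and
\begin{equation}\label{eq:R}
R^{-1}=1-\sum_ia_iRa_i .
\end{equation}
After shrinking the disk, $R$ is continuous and $a\not\cong a^*$, by Lemma \ref{lem:coprime}.

The linearization of \eqref{eq:R} in $R$ is singular only if $\Gamma\mapsto\sum(Ra_i)\Gamma(R^*a_i^*)^*$ has eigenvalue $1$. By Lemma \ref{lem:equal} and \eqref{eq:recover}, this would give $a\cong a^*$. So $R$ is holomorphic, by the implicit function theorem.

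The two summands of $K$ give the same spectral radius, since $(R^*a_i^*)^*=R^{-1}(Ra_i)R$. The spectral radius of a positive map is an eigenvalue. Therefore
\[
\det\Big(1-\sum_iR(z)a_i(z)\otimes\overline{R(w)a_i(w)}\Big)
\]
vanishes for $z=w$. It is holomorphic in $(z,\bar w)$, so it vanishes identically. Lemma \ref{lem:equal} and \eqref{eq:recover} now give $a(z)\cong a(w)$ throughout the disk, contradicting Lemma \ref{lem:coprime}.
\end{proof}

We fix any semialgebraic choice of such solutions, the same for equal factors. This defines the kernel \eqref{eq:kernel}.

\subsection{The Two-Point Operator}

Consider two factors, at two points, and mark the objects attached to the second with a prime. On $n\times n'$ matrices define
\[
\cS^\times[\Gamma]=\sum_iA_i\Gamma A_i',\qquad\cT[\Gamma]=M\,\cS^\times[\Gamma]\,M'^*=\sum_iK_i\Gamma K_i'^* .
\]
The kernel $\cC_P(z,w)$ is the sum of $-\log|\det(1-\cT)|$ over all ordered pairs of factors.

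\begin{lemma}\label{lem:T}
\begin{enumerate}
\item The spectrum of $\cT$ lies in the closed unit disk. If it contains $1$, then $a'\cong a$ or $a'\cong a^*$.
\item Suppose that $a'=a\not\cong a^*$ and that $M'=M$ is a bulk solution. Then $1$ is an algebraically simple eigenvalue of $\cT$. The complementary spectral projection $\Pi$ is the projection along $V$ onto $\{\Gamma:\Tr(B\Gamma)=0\}$.
\item If $M$ is an exterior solution, then for $0\le t\le1$,
\[
\big\|\big(A_0-(1-t)\cS[M]-\sqrt t\,H(x)\big)^{-1}\big\|\le4n\|W\|^3\|M\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:equal} and \eqref{eq:recover}, an eigenvalue $1$ forces $a\oplus a^*$ and $a'\oplus a'^*$ to share an irreducible summand. This proves Point 1.

For Point 2, a nontrivial invariant subspace of $K$ would be one of the two summands of $a^*\oplus a$. This is impossible, because the off-diagonal blocks of $K_i$ are $-iV_1a_i$ and $-iV_2a_i^*$. So $K$ is irreducible, and by \eqref{eq:intertwine} and Schur's lemma the fixed space of $\cT$ has dimension one. A contraction has no Jordan block at $1$. By \eqref{eq:perron}, $V$ and $\Tr(B\,\cdot)$ are right and left eigenvectors.

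For Point 3, realize $x_i=\ell_i+\ell_i^*$ on the full Fock space, with $\ell_i^*\ell_l=\delta_{il}$. Multiplying the operator on the left by $M$ gives
\[
1+t\sum K_i^2-\sqrt t\sum K_i\otimes x_i=\Big(1-\sqrt t\sum K_i\otimes\ell_i^*\Big)\Big(1-\sqrt t\sum K_i\otimes\ell_i\Big).
\]
The $p$th powers of $\sum K_i\otimes\ell_i^*$ and of $\sum K_i\otimes\ell_i$ have squared norm at most $\sum_{|\mathbf i|=p}\Tr K_{\mathbf i}K_{\mathbf i}^*\le n\|W\|(1-\|W\|^{-1})^p$. Now sum the two Neumann series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Points 1 and 3]
By Lemmas \ref{lem:coprime} and \ref{lem:T}, $\det(1-\cT)$ is a bounded semialgebraic function of $(z,w)$ which is nonzero almost everywhere. Lemma \ref{lem:sa} gives Point 1.

For almost every $z_0$ the following hold: all the solutions are real analytic and of constant type near $z_0$; unequal factors are not similar at $z_0$; no factor is similar to the adjoint of a factor at $z_0$; and each factor has a trace $\Tr a_{\mathbf i}$ with nonzero derivative at $z_0$. By Lemma \ref{lem:T}, only the ordered pairs of equal bulk factors make $\cC_P$ singular at $(z_0,z_0)$. Let $m$ be the number of these pairs. If $m=0$, all factors are exterior, and Point 3 of that lemma with $t=1$ shows that $P(x)-z_0$ is invertible. Then $z_0$ is outside the support of the Brown measure.

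For a pair of equal bulk factors, let $\lambda(z,w)$ be the simple eigenvalue of $\cT$ near $1$. It remains to show that $1-\lambda=|z-w|^2g(z,w)$ with $g$ real analytic and $g(z_0,z_0)\ne0$.

Put $p=1\oplus0$, $q=0\oplus1$ and $\Gamma_0=qM'^*-Mp$. We have $A_0q=pA_0$, and $A_iq-pA_i'$ is divisible by $z-w$. Modulo $z-w$, the Dyson equations for $M$ and $M'^*$ give
\[
M^{-1}\Gamma_0(M'^*)^{-1}=-\sum A_iMA_iq+\sum pA_i'M'^*A_i'\equiv\cS^\times[\Gamma_0].
\]
So $(1-\cT)\Gamma_0$ is divisible by $z-w$, while $\Gamma_0=iV$ on the diagonal. Applying the left eigenvector, we see that $1-\lambda$ is divisible by $z-w$. Interchanging $p$ and $q$ gives divisibility by $\bar z-\bar w$, and hence the function $g$.

Finally, apply similarities making $V=V'=1$, and let $\Gamma$ be an eigenvector for $\lambda$ close to $1$. Put $Y_i=K_i^*\Gamma-\Gamma K_i'^*$. Let $\varphi$ be the faithful state invariant under $\Gamma\mapsto\sum K_i'\Gamma K_i'^*$, which exists by \eqref{eq:perron}. Expanding the square gives
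\[
\varphi\Big(\sum Y_i^*Y_i\Big)=2\re(1-\lambda)\,\varphi(\Gamma^*\Gamma).
\]
Thus $K'$ is within $C|1-\lambda|^{1/2}$ of a tuple similar to $K$. By \eqref{eq:recover}, the trace of a given word in $a^*\oplus a$ changes by at most $C|1-\lambda|^{1/2}$ between $z$ and $w$. One such trace has nonzero differential at $z_0$, so $g(z_0,z_0)\ne0$. The scaling limit follows because $\int\Delta f=0$.
\end{proof}

\section{An A Priori Bound on the Variance}\label{sec:apriori}

From now on, $\bbD$ is a fixed disk containing the support of $f$. This section proves the following bound, which requires no information about the solutions of \eqref{eq:dyson0}.

\begin{proposition}\label{prop:apriori}
For every $\beta>0$ and all large $N$, we have $\int_\bbD\Var F_z\,d^2z\le N^\beta$.
\end{proposition}

We will use the trivial bound $\int_\bbD\E|F_z|^p\,d^2z\le C_pN^p$, which follows from $F_z=\sum\log|\lambda_k-z|^2$.

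\subsection{The Least Singular Value}

Least singular value estimates are the main step in \cite{CGH,Han1,Han2}. We need only an averaged version, which has a short proof.

\begin{lemma}\label{lem:lsv}
For every $p\ge1$, we have $\int_\bbD\E\big(\log^+\|L_z(X)^{-1}\|\big)^p\,d^2z\le C_p(\log N)^p$.
\end{lemma}

\begin{proof}
Let $k$ be the size of $c_0$. The event $\max\|X_i\|>3$ has exponentially small probability, and $\log\|L_z^{-1}\|\le kN\log^+\|L_z\|+|F_z|$. So this event is negligible, and we work on its complement.

Suppose that $\|L_z\psi\|\le\sigma$ for a unit vector $\psi=(\psi_1,\dots,\psi_k)$. Choose a $k$-dimensional subspace of $\C^N$ containing the $\psi_l$, and a $(d+1)k$-dimensional subspace containing it and its images under the $X_i$. In orthonormal bases, $z$, $\psi$ and the restrictions of the $X_i$ form a point of a compact semialgebraic set that does not depend on $N$. On this set $\|L_z\psi\|^2$ is a polynomial. If it has no zero, $\sigma$ is bounded below. Otherwise \L ojasiewicz's inequality gives $z'$ and $X'\in M_N(\C)^d$ with $\det L_{z'}(X')=0$, at Euclidean distance at most $C\sigma^c$ from $(z,X)$.

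We may take $z$ to be Gaussian. It therefore suffices to prove the following. If $g\ne0$ is a polynomial of degree at most $D$ on $\C^n$ and $\xi$ is standard Gaussian in $\R^n$, then
\begin{equation}\label{eq:tube}
\Pb\big(g\text{ has a complex zero within distance }\varrho\text{ of }\xi\big)\le CD^3\sqrt n\,\varrho .
\end{equation}
Write $g(\xi+y)/g(\xi)=\sum_lg_l(y)$ with $g_l$ homogeneous of degree $l$. On the event in \eqref{eq:tube}, some $l\ge1$ has $\sup_{|y|\le1}|g_l(y)|\ge(2\varrho)^{-l}$. Let $\xi'$ be an independent copy of $\xi$. If $g_l=\sum\gamma_\alpha y^\alpha$, the top Hermite component and Cauchy--Schwarz give
\[
\E_{\xi'}|g_l(\xi')|^2\ge\sum_\alpha|\gamma_\alpha|^2\alpha!\ge\sup_{|y|\le1}|g_l(y)|^2 .
\]
The Carbery--Wright inequality \cite{CW} states that $\Pb(|g_l(\xi')|\le s^l\|g_l\|_{L^2})\le Cls$. So $|g_l(\xi')|\ge(CD\varrho)^{-l}$ with conditional probability at least $1/2$. Up to sign, $g_l(\xi')$ is an elementary symmetric function of the reciprocals of the roots of $\zeta\mapsto g(\xi+\zeta\xi')$. Hence there is then a root with $|\zeta|\le CD^2\varrho$.

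On the other hand, condition on $\xi'$ and on the component of $\xi$ orthogonal to it. The line contains at most $D$ roots, and the position of $\xi$ on it is standard Gaussian. So a root with $|\zeta|\le s$ occurs with probability at most $Ds\sqrt n$. This proves \eqref{eq:tube}.
\end{proof}

\subsection{Random Characteristics}

\begin{lemma}\label{lem:one}
Let $A_1,\dots,A_d$ be Hermitian, and let $M$ satisfy $V:=-\im M>0$. Assume that $A_i$, $M^{\pm1}$ and $V^{\pm1}$ have norms bounded by a fixed power of $N$. Put $b_t=M^{-1}+t\cS[M]$. Let $T\le1$, and suppose that $\im b_T\ge\delta V^{-1}$, where $\delta\ge N^{-1+\beta}$ for a fixed $\beta>0$. Then w.o.p.
\[
\big\|V^{-1/2}\big(\tr_N(b_T-H_T)^{-1}-M\big)V^{-1/2}\big\|\le\frac{C\log^2N}{N\delta}.
\]
If also $\im b_T\le3\delta V^{-1}$, then $\log|\det(b_T-H_T)|$ is w.o.p.\ within $C\log^2N$ of a deterministic number.
\end{lemma}

\begin{proof}
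A congruence by $V^{1/2}$ reduces the lemma to the case $V=1$. Then $B_t:=\im b_t$ is decreasing and $B_t\ge\delta+(T-t)\sum A_i^2$. Hence
\[
\|B_t^{-1/2}A_i\|^2\le\omega_t:=\min\{(T-t)^{-1},N^C\},\qquad\int_0^T\omega_t\,dt\le C\log N .
\]
Let $\tilde b$ solve $d\tilde b=\cS[\tilde m]\,dt$ with $\tilde b_0=b_0$, where $\tilde G=(\tilde b-H)^{-1}$ and $\tilde m=\tr_N\tilde G$. By \eqref{eq:itoG}, $d\tilde G=\tilde G\,dH\,\tilde G$. Stop when $\|\tilde m_t-M\|$ or $\|B_t^{-1/2}(\tilde b_t-b_t)B_t^{-1/2}\|$ reaches $1/2$. Until then, \eqref{eq:ward} gives
\begin{equation}\label{eq:wardrandom}
\|B_t^{1/2}\tilde GB_t^{1/2}\|\le2,\qquad\tr_N(\tilde GB_t\tilde G^*)\le3,\qquad\tr_N(\tilde G^*B_t\tilde G)\le3 .
\end{equation}

For $u,v\in\C^n$, the martingale $u^*\tilde mv$ has quadratic variation at the rate $N^{-2}\sum_i\|\Tr_n(A_i\tilde Gvu^*\tilde G)\|_2^2$. Under the partial trace, we may replace the argument by
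\[
(B_t^{-1/2}A_i)\,(\tilde GB_t^{1/2})\,(B_t^{-1/2}vu^*B_t^{-1/2})\,(B_t^{1/2}\tilde GB_t^{1/2}).
\]
We bound the second factor in the norm $\|\cdot\|_2$ and the others in operator norm. The rate is thus at most
\begin{equation}\label{eq:rate}
CN^{-2}\,\omega_t\,|B_t^{-1/2}u|^2\,|B_t^{-1/2}v|^2 .
\end{equation}
We also have $\tilde b_t-b_t=\int_0^t(t-s)\,\cS[d\tilde m_s]$ and $\|B_s^{-1/2}A_iB_t^{-1/2}\|^2\le1/(\delta(T-s))$. Applying \eqref{eq:rate} to both expressions, we find that w.o.p., up to the stopping time,
\begin{equation}\label{eq:close}
\|B_t^{1/2}(\tilde m_t-M)B_t^{1/2}\|\le\frac{\log^2N}{N},\qquad\|B_t^{-1/2}(\tilde b_t-b_t)B_t^{-1/2}\|\le\frac{\log^2N}{N\delta}.
\end{equation}
Since $B_t\ge\delta$, the stopping time is w.o.p.\ not reached.

For $b$ on the segment from $\tilde b_T$ to $b_T$, put $G=(b-H_T)^{-1}$ and $\Xi=\tilde b_T-b$. Then $G-\tilde G=\tilde G(\Xi+\Xi G\Xi)\tilde G$. By \eqref{eq:wardrandom} and \eqref{eq:close}, $\|\tr_NG-M\|\le C\log^2N/(N\delta)$. This proves the first claim.

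Put $e=\tilde m-M$. By \eqref{eq:itodet}, $\log\det(\tilde b_T-H_T)$ equals a deterministic number plus
\[
-\int_0^T\Tr(\tilde G\,dH)+N\Tr\big(M(\tilde b_T-b_T)\big)+\frac N2\int_0^T\Tr(e\,\cS[e])\,dt .
\]
The martingale has rate at most $C\sum_i\|B_t^{-1/2}A_i\tilde GB_t^{1/2}\|_2^2\le C\omega_t$. By \eqref{eq:close}, $|\Tr(e\,\cS[e])|\le C\omega_t\log^4N/(N^2\delta)$, so the last term is $o(1)$. Moving from $\tilde b_T$ to $b_T$ cancels the middle term. Since $\|B_T\|\le3\delta$, the error in this step is at most $C\log^4N/(N\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
In this proof, $A_0$ and $A_i$ are the Hermitian matrices with upper right corners $c_0-ze$ and $c_i$, so that $F_z=\log|\det(A_0-H(X))|$. The logarithm $\phi_0(z)=(\Tr\otimes\tau)\log|A_0-H(x)|$ of the Fuglede--Kadison determinant is subharmonic in $z$ \cite{Brown} and finite for large $z$. Hence it is finite almost everywhere.

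For $B>0$, multiplicativity of this determinant gives
\[
\phi(A_0+iB)=\log\det B+\tfrac12(\Tr\otimes\tau)\log\Big(1+\big(B^{-1/2}(A_0-H(x))B^{-1/2}\big)^2\Big).
\]
This is at least $\log\det B$ and at least $\phi_0(z)$. So for $\delta<1/2$ the function $\phi(A_0+iB)-2\delta\log\det B$ is bounded below. Its gradient for the complete invariant metric on positive matrices is $B^{1/2}VB^{1/2}-2\delta$, where $V=-\im M(A_0+iB)$. By Ekeland's principle \cite{Eke}, the gradient is arbitrarily small somewhere. Thus there is $B$ with
\begin{equation}\label{eq:barrier}
\delta V^{-1}\le B\le3\delta V^{-1}.
\end{equation}

Take $\delta=N^{-1+\beta/3}$, where we may assume $\beta<1$. Condition \eqref{eq:barrier} is semialgebraic in $(z,\delta,B)$. By Lemma \ref{lem:sa}, we can achieve $\|B^{\pm1}\|\le N^C$ for all $z\in\bbD$ outside a set of area $N^{-10}$. That set is negligible by the trivial bound. For the other $z$, Lemma \ref{lem:one} applies with $M=M(A_0+iB)$, $T=1$ and $b_1=A_0+iB$.

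Let $\mu_k$ be the eigenvalues of $B^{-1/2}(A_0-H_1)B^{-1/2}$. Then w.o.p.
\[
\sum_k\frac1{1+\mu_k^2}=-N\Tr\big(B\,\im\tr_N(b_1-H_1)^{-1}\big)\le CN\delta .
\]
Using $\log(1+\mu^{-2})\le2(1+\mu^2)^{-1}\log(3+\mu^{-2})$, we obtain
\[
0\le\log|\det(b_1-H_1)|-F_z=\tfrac12\sum_k\log(1+\mu_k^{-2})\le CN\delta\log\big(3+N^C\|L_z^{-1}\|\big).
\]
Lemmas \ref{lem:lsv} and \ref{lem:one} now bound the integral of $\Var F_z$ by $C(N\delta)^2\log^4N$.
\end{proof}

\section{Resolvents along the Characteristics}\label{sec:char}

\subsection{Good Points and a Single Resolvent}

Let $\Lambda=N^\kappa$, where $\kappa>0$ will be small. We call $z\in\bbD$ a \emph{good point} if the objects of Section \ref{sec:kernel} are defined at $z$, no factor is similar to its adjoint, and the following have norm at most $\Lambda$:
\begin{itemize}
\item the matrices $(c_0-ze)^{\pm1}$, and the triangularizing matrix and its inverse;
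\item for every factor, $a_i$, $(\sum a_ia_i^*)^{-1}$, $M^{\pm1}$ and $W^{\pm1}$;
\item for every bulk factor, $B^{-1}$ and the operators $(1-t\cT)^{-1}\Pi$, $0\le t<1$, of Lemma \ref{lem:T}(2).
\end{itemize}
Two good points form a \emph{good pair} if $\|(1-t\cT)^{-1}\|\le\Lambda$ for all $t\in[0,1]$ and all pairs of factors at these points. By Lemmas \ref{lem:sa}, \ref{lem:coprime} and \ref{lem:T}, the remaining points of $\bbD$ and the remaining pairs in $\bbD^2$ have measure at most $C\Lambda^{-c}$.

We write $u\lesssim v$ if $u\le\Lambda^Cv$ for large $N$, with $C$ independent of $\kappa$. Set
\[
\delta=\Lambda^\nu/N,\qquad t_1=1-\delta,\qquad\eta_t=1-t,\qquad\varepsilon=N^{-1.02}.
\]
Here $\nu$ is a large constant. Throughout this section the exponents $C$ do not depend on $\nu$, so $1/(N\delta)$ absorbs any of them.

For a factor at a good point and $0\le t\le t_1$, define
\[
b_t=\begin{cases}A_0-\eta_t\cS[M]&\text{for a bulk solution,}\\ A_0-\eta_t\cS[M]+i\varepsilon&\text{for an exterior solution.}\end{cases}
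\]
In both cases $b_t$ is chiral and $\dot b=\cS[M]$. Put $G_t=(b_t-H_t)^{-1}$ and $e_t=\tr_NG_t-M$. Then $\|G_t\|\le N^2$, and
\begin{equation}\label{eq:dG}
dG=G\,dH\,G+G\,\cS[e]\,G\,dt .
\end{equation}

\begin{lemma}\label{lem:single}
W.o.p., for all $t\le t_1$,
\[
\|G_t\|\lesssim\eta_t^{-1},\qquad\|G_t\|_2^2\lesssim\eta_t^{-1},\qquad\|e_t\|\lesssim(N\eta_t)^{-1}.
\]
For an exterior solution, $\|G_t\|\lesssim1$ w.o.p.
\end{lemma}

\begin{proof}
For a bulk solution, $\im b_t=\eta_tB\ge\eta_t\Lambda^{-2}V^{-1}$. Lemma \ref{lem:one} with $T=t$ bounds $e_t$, and \eqref{eq:ward} gives the other two bounds.

For an exterior solution, Lemma \ref{lem:T}(3) and \eqref{eq:bbvh} give $\|G_t\|\lesssim1$. Run the random characteristic $\tilde b$ from $b_0$ as in Lemma \ref{lem:one}, and stop it if this bound fails or if $\|\tilde b-b\|$ reaches $N^{-1/2}$. Until then $\|\tilde G\|\lesssim1$. The martingale $\tilde m$ starts within $\Lambda^C\varepsilon$ of $M$ and has quadratic variation $\lesssim N^{-2}$. So w.o.p.\ $\|\tilde m-M\|+\|\tilde b-b\|\lesssim1/N$, and therefore $\|e_t\|\lesssim1/N$.
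\end{proof}

\subsection{Two Resolvents}

Take any two factors at good points, possibly the same, and put
\[
\Theta_t[\Gamma]=\tr_N(G_t\,\Gamma\,G_t'^*),\qquad\hat\Theta_t[\Gamma]=(1-t\cT)^{-1}[M\Gamma M'^*].
\]

\begin{lemma}\label{lem:two}
W.o.p., for all $t\le t_1$, we have $\|\Theta_t-\hat\Theta_t\|\lesssim(N\eta_t^2)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:dG} and It\^o's formula,
\[
d\Theta=\Theta\,\cS^\times\Theta\,dt+\mathcal R\,dt+d\mathcal Z,
\]
where $\mathcal Z$ is a martingale and $\mathcal R$ collects the two terms containing $e$ or $e'$. Each term of $\mathcal R$ has three resolvents, so $\|\mathcal R\|\lesssim(N\eta^3)^{-1}$ by Lemma \ref{lem:single}. The rate of $\mathcal Z$ is $N^{-2}$ times the squared $\|\cdot\|_2$ norms of products of three resolvents, and hence is $\lesssim N^{-2}\eta^{-5}$.

The function $\hat\Theta$ solves $\partial_t\hat\Theta=\hat\Theta\cS^\times\hat\Theta$, and $\|\Theta_0-\hat\Theta_0\|\lesssim1/N$. The propagator of the linear equation with coefficient $\hat\Theta_t\cS^\times$ is
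\begin{equation}\label{eq:U}
U(t,s)=(1-t\cT)^{-1}(1-s\cT)=1+(t-s)\cT(1-t\cT)^{-1}.
\end{equation}
By Lemma \ref{lem:equal}, $\|U(t,s)\|\lesssim\eta_s/\eta_t$. The propagator acting on the right is $\hat\Theta_0^{-1}U\hat\Theta_0$ and obeys the same bound. Let $u(t)=N\eta_t^2\|\Theta_t-\hat\Theta_t\|$. Duhamel's formula gives, w.o.p.,
\[
u(t)\lesssim1+\int_0^t\frac{ds}{\eta_s}+\Big(\int_0^t\frac{ds}{\eta_s}\Big)^{1/2}+\int_0^t\frac{u(s)^2}{N\eta_s^2}\,ds\lesssim1+\frac{\sup_{s\le t}u(s)^2}{N\delta}.
\]
For $\nu$ large, continuity gives $u\lesssim1$.
\end{proof}

\subsection{Overlaps in the Bulk}

Now let both solutions be of bulk type. Put $I_t=-\im G_t$, which is positive and block diagonal. Let $t_0\le t_1$, and let $Q$ be an $\cF_{t_0}$-measurable $nN\times n'N$ matrix with $\|Q\|_2\le1$. For $t_0\le t\le t_1$ define
\[
\cJ_t=\langle I_t\,Q\,I_t'\,Q^*\rangle,\qquad\theta_t=\tr_N(G_tQG_t'^*).
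\]
By \eqref{eq:ward},
\begin{equation}\label{eq:GQG}
\|\mathcal GQ\mathcal G'\|_2^2\lesssim\cJ_t/\eta_t^2\qquad\text{for }\mathcal G\in\{G_t,G_t^*\},\ \mathcal G'\in\{G_t',G_t'^*\}.
\end{equation}
We call the four matrices $Q$, $\Sigma Q$, $Q\Sigma$, $\Sigma Q\Sigma$ the \emph{variants} of $Q$. They all have the same $\cJ_t$.

\begin{proposition}\label{prop:overlap}
Assume one of the following.
\begin{enumerate}
\item The two points form a good pair. In this case put $\omega=0$.
\item The two resolvents coincide, and w.o.p.\ $|\langle I_tQ'\rangle|\le\omega/(N\eta_t)$ for all $t\in[t_0,t_1]$ and all variants $Q'$ of $Q$.
\end{enumerate}
Then, for $t_0\le t\le t_1$,
\[
\E\cJ_t\lesssim\eta_{t_0}^{-3}+\frac{\omega^2}{N^2\eta_t^3},\qquad\E\|\theta_t\|^2\lesssim\eta_{t_0}^{-4}+\frac{\omega^2}{N^2\eta_t^4}+\frac{\eta_{t_0}^{-3}}{N^2\eta_t^3}.
\]
\end{proposition}

\begin{proof}
Let $u(t)$ be the maximum of $(\E\|\theta_t\|^2)^{1/2}$ over the variants, and let $v(t)=\sup_{t_0\le s\le t}(\E\cJ_s)^{1/2}$. At time $t_0$ we have $u\lesssim\eta_{t_0}^{-2}$ and $v^2\lesssim\eta_{t_0}^{-2}$. It\^o's formula gives
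\[
d\theta=\hat\Theta\cS^\times[\theta]\,dt+(\Theta-\hat\Theta)\cS^\times[\theta]\,dt+\mathcal R\,dt+d\mathcal Z .
\]
Here $\mathcal R$ consists of $\tr_N(G\cS[e]\,GQG'^*)$ and a similar term with $e'$. By Lemma \ref{lem:single} and \eqref{eq:GQG}, w.o.p.\ $\|\mathcal R\|\lesssim\cJ^{1/2}/(N\eta^{5/2})$, and the martingale $\mathcal Z$ has rate $\lesssim\cJ/(N^2\eta^4)$.

In case 1, the propagator \eqref{eq:U} satisfies $\|U\|\lesssim1$. In case 2, $\|\Pi U\|\lesssim1$, and we apply Duhamel's formula only to $\Pi\theta$. The remaining component is determined by \eqref{eq:ward}:
\[
\Tr(B\theta_t)=\langle G_t^*BG_t\,Q\rangle=\langle I_tQ\rangle/\eta_t .
\]
In both cases, Lemma \ref{lem:two} and the It\^o isometry give
\[
u(t)\lesssim\eta_{t_0}^{-2}+\frac\omega{N\eta_t^2}+\frac{v(t)}{N\eta_t^{3/2}}+\int_{t_0}^t\frac{u(s)}{N\eta_s^2}\,ds .
\]
The first three terms increase with $t$, and the kernel in the last has integral at most $1/(N\delta)$. So the last term can be dropped:
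\begin{equation}\label{eq:u}
u(t)\lesssim\eta_{t_0}^{-2}+\frac\omega{N\eta_t^2}+\frac{v(t)}{N\eta_t^{3/2}}.
\end{equation}

We turn to $\cJ$. By \eqref{eq:ward} and Lemma \ref{lem:single}, w.o.p.\ the drift $-\im(G\cS[e]G)$ of $I_t$ is bounded above by $\Lambda^CI_t/(N\eta_t^2)$, and similarly for $I_t'$. The cross variation of $I$ and $I'$ contributes to $d\cJ$ a linear combination of the four terms
\[
\Tr\Big(\cS^\times\big[\tr_N(\mathcal GQ\mathcal G')\big]\,\tr_N(\mathcal G'Q^*\mathcal G)\Big)\,dt,
\]
with $\mathcal G,\mathcal G'$ as in \eqref{eq:GQG}. Since $G^*=-\Sigma G\Sigma$, each partial trace has the same norm as $\theta$ for some variant. Therefore
\begin{equation}\label{eq:dJ}
\frac d{dt}\E\cJ_t\lesssim u(t)^2+\frac{\E\cJ_t}{N\eta_t^2}+N^{-10}.
\end{equation}
Inserting \eqref{eq:u} and integrating, we get
\[
v(t)^2\lesssim\eta_{t_0}^{-3}+\frac{\omega^2}{N^2\eta_t^3}+\frac{v(t)^2}{N\delta}.
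\]
The last term is absorbed for $\nu$ large. This proves the first bound, and \eqref{eq:u} gives the second.
\end{proof}

\section{The Central Limit Theorem}\label{sec:clt}

We now fix $\nu$ so large that the results of Section \ref{sec:char} hold and that the errors marked $\lesssim1/(N\delta)$ in Section \ref{sec:mart} tend to $0$. After Section \ref{sec:mart}, the exponents hidden in $\lesssim$ may depend on $\nu$. We choose $\kappa$ so small that all the powers of $\Lambda$ that occur are at most $N^{0.001}$.

We realize the GUE matrices as $X(t_1)/\sqrt{t_1}$. For a factor at a good point, put $\sH=\sqrt{t_1}A_0-H_{t_1}$. Up to an additive constant, this factor contributes $\log|\det\sH|$ to $F_z$. We write
\begin{equation}\label{eq:decomp}
\log|\det\sH|=\log|\det(b_{t_1}-H_{t_1})|+D-\cE,
\end{equation}
where
\[
D=\log|\det(\sH+i\varepsilon)|-\log|\det(b_{t_1}-H_{t_1})|,\qquad\cE=\log|\det(\sH+i\varepsilon)|-\log|\det\sH| .
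\]

\subsection{The Martingale}\label{sec:mart}

By \eqref{eq:itodet}, the first term in \eqref{eq:decomp} is a deterministic number plus
\begin{equation}\label{eq:mart}
-\int_0^{t_1}\Tr(G\,dH)-\frac N2\int_0^{t_1}\Tr(e\,\cS[e])\,dt .
\end{equation}
The second integral, with its factor $N$, is w.o.p.\ $\lesssim1/(N\delta)$ by Lemma \ref{lem:single}. The first is real, by chirality. Let $\cM_z$ be the sum over the factors of these martingales.

For two factors, writing out the indices shows that the covariation of the two martingales has rate
\[
\sum_i\big\langle\Tr_n(A_iG)\Tr_{n'}(A_i'G'^*)\big\rangle=\operatorname{Trace}(\cS^\times\Theta_t),
\]
the trace being that of an operator on $n\times n'$ matrices. Moreover, $\operatorname{Trace}(\cS^\times\hat\Theta_t)=-\partial_t\log\det(1-t\cT)$. By Lemma \ref{lem:two}, for all good $z$ and $w$,
\begin{equation}\label{eq:bracket}
\E\Big|[\cM_z,\cM_w]_{t_1}+\sum\log|\det(1-t_1\cT)|\Big|\lesssim\frac1{N\delta},
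\end{equation}
where the sum runs over pairs of factors. In particular,
\begin{equation}\label{eq:varM}
\Var\cM_z\le C\log N .
\end{equation}

\subsection{The Smallest Singular Values}

Write $G=G_{t_1}$ and $G^y=(\sH+iy)^{-1}$ for $\varepsilon\le y\le\delta$. The matrix $\Xi=b_{t_1}-\sqrt{t_1}A_0-iy$ has norm $\lesssim\delta$, and
\begin{equation}\label{eq:Gy}
G^y-G=G\,\Xi\,G^y=G\,(\Xi+\Xi G^y\Xi)\,G .
\end{equation}
In particular, $\|G^y\|_2\lesssim\delta^{1/2}/y$ w.o.p. The gradient of $D$ with respect to $X_i(t_1)$ is
\[
\nabla_iD=-\Tr_n\big(A_i(G^\varepsilon-G)\big).
\]

For an exterior solution, $G$ and $G^\varepsilon$ have norm $\lesssim1$ w.o.p., by Lemma \ref{lem:single} and \eqref{eq:Gy}. Thus w.o.p.\ $\cE\lesssim N\varepsilon^2$ and $\|\nabla_iD\|\lesssim\delta$. The Gaussian Poincar\'e inequality gives $\Var D\lesssim\delta^2$. The next two lemmas concern bulk solutions.

\begin{lemma}\label{lem:eth}
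Let $Q$ be $\cF_{t_0}$-measurable and block off-diagonal, with $\|Q\|_2\le1$. Then, for $\varepsilon\le y\le\delta$,
\[
\E\big|\langle(G^y-G)Q\rangle\big|^2\lesssim N^{-0.96}\,\eta_{t_0}^{-3}.
\]
\end{lemma}

\begin{proof}
Since $I_t$ is block diagonal, case 2 of Proposition \ref{prop:overlap} holds with $\omega=0$. By \eqref{eq:Gy} and \eqref{eq:GQG}, w.o.p.
\[
\big|\langle(G^y-G)Q\rangle\big|\lesssim\delta\,\|\tr_N(GQG)\|+\delta^2\|G^y\|_2\|GQG\|_2\lesssim\delta\|\theta_{t_1}\|+\delta^{3/2}y^{-1}\cJ_{t_1}^{1/2},
\]
where $\theta$ is formed with the variant $Q\Sigma$. Now apply the proposition.
\end{proof}

\begin{lemma}\label{lem:wegner}
The least singular value $\sigma$ of $\sH$ satisfies $\Pb(\sigma\le N^{-1.01})\lesssim N^{-0.02}$.
\end{lemma}

\begin{proof}
Let $u,v$ be left and right unit singular vectors for the least singular value of the upper right corner of $\sH$. Put $\rho_u=N\tr_N(uu^*)$ and $\rho_v=N\tr_N(vv^*)$. These are positive matrices of trace one.

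We first show that $\rho_v$ is well conditioned. Up to a scalar close to $1$, the matrix $\sH$ has the same law as $\sqrt tA_0-H_t$ with $t=1-N^{-2/3}$, and we use this realization for the moment. If $\sigma\le1/N$, then $\psi=(0,v)$ satisfies $\|(b_t-H_t)\psi\|\lesssim\eta_t$. Hence, by \eqref{eq:GQG},
\[
|\psi^*Q\psi|^2\lesssim\eta_t^4\,N\|G_t^*QG_t\|_2^2\lesssim N\eta_t^2\,\cJ_t .
\]
Take $t_0=0$ and $Q=0\oplus\Gamma$ with $\Tr(V_2\Gamma)=0$. By Lemma \ref{lem:single}, case 2 of Proposition \ref{prop:overlap} holds with $\omega\lesssim1$, so $\E\cJ_t\lesssim1$. Letting $\Gamma$ run through an orthonormal basis, we obtain
\[
\E\big[\|\rho_v-V_2/\Tr V_2\|^2;\ \sigma\le1/N\big]\lesssim N^{-1/3}.
\]
So $\|\rho_v^{-1}\|\lesssim1$ on $\{\sigma\le1/N\}$, outside an event of probability $\lesssim N^{-1/3}$.

Return to time $t_1$. Let $y=N^{-1.01}$, and write $m^y=\tr_NG^y=R^y-iV^y$ with $R^y$, $V^y$ Hermitian. Gaussian integration by parts in $(\sH+iy)G^y=1$ gives
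\[
t_1\E\Tr(m^y\cS[m^y])=\E\Tr\big((\sqrt{t_1}A_0+iy)\,m^y\big)-n .
\]
The matrix $R^y$ is block off-diagonal, and $\E\|R^y\|^2\lesssim1$ by Lemmas \ref{lem:single} and \ref{lem:eth}. The matrix $V^y\ge0$ is block diagonal. Hence $\Tr(m^y\cS[m^y])=\Tr(R^y\cS[R^y])-\Tr(V^y\cS[V^y])$, and it follows that
\[
\E\Tr(V^y\cS[V^y])\lesssim1 .
\]
If $\sigma\le y$, then $V^y\ge(2Ny)^{-1}(\rho_u\oplus\rho_v)$. If in addition $\|\rho_v^{-1}\|\lesssim1$, then
\[
\Tr(V^y\cS[V^y])\ge\frac1{2(Ny)^2}\sum_i\Tr(\rho_ua_i\rho_va_i^*)\gtrsim(Ny)^{-2}.
\]
Markov's inequality gives $\Pb(\sigma\le y)\lesssim(Ny)^2+N^{-1/3}$.
\end{proof}

We can now discard $\cE$ for a bulk solution. Let $\sigma_k$ be the singular values of $\sH$, so that $\cE=\frac12\sum\log(1+\varepsilon^2/\sigma_k^2)$. We have w.o.p.
\[
\sum_k\frac{\delta^2}{\sigma_k^2+\delta^2}=N\delta^2\|G^\delta\|_2^2\lesssim1 .
\]
Hence $\cE\lesssim\log(3+1/\sigma)$, and $\cE\lesssim N^{-0.02}$ if $\sigma\ge N^{-1.01}$. At a good point, $1/\sigma\lesssim\|L_z^{-1}\|$, because each factor is a diagonal block of a triangular form of $L_z$. Lemmas \ref{lem:lsv} and \ref{lem:wegner} and the Cauchy--Schwarz inequality show that the integral of $\E\cE^2$ over the good points tends to $0$.

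Let $\Omega_N$ be the set of good points, and let $D_z$ be the sum of $D$ over the bulk factors at $z$. We have proved that
\begin{equation}\label{eq:three}
\int_{\Omega_N}\Var(F_z-\cM_z-D_z)\,d^2z\longrightarrow0 .
\end{equation}

\subsection{Averaging the Remainder}

\begin{proposition}\label{prop:remainder}
As $N\to\infty$, we have $\Var\int_{\Omega_N}\Delta f(z)\,D_z\,d^2z\to0$.
\end{proposition}

\begin{proof}
Let $t_0=1-N^{-1/4}$. We treat $\E_{t_0}D_z$ and $\bar D_z=D_z-\E_{t_0}D_z$ separately.

For one bulk factor, the gradient of $\E_{t_0}D$ with respect to $X_i(t_0)$ is $Y_i=\E_{t_0}\nabla_iD$. Put $|Y|^2=\sum\|Y_i\|_2^2$ and $Q=|Y|^{-1}\sum A_i\otimes Y_i$, with $Q=0$ if $Y=0$. Then $Q$ is $\cF_{t_0}$-measurable and block off-diagonal, $\|Q\|_2\lesssim1$, and $|Y|=-\E_{t_0}\langle(G^\varepsilon-G)Q\rangle$. The Poincar\'e inequality and Lemma \ref{lem:eth} give
\begin{equation}\label{eq:early}
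\Var\E_{t_0}D\le\E|Y|^2\lesssim N^{-0.96+0.75}=N^{-0.21}.
\end{equation}

Next take two bulk factors at a good pair of points. By the Clark--Ocone formula,
\[
\E\big[(D-\E_{t_0}D)(D'-\E_{t_0}D')\big]=\int_{t_0}^{t_1}\sum_i\E\big\langle\E_t\nabla_iD\;\E_t\nabla_iD'\big\rangle\,dt .
\]
For fixed $t$, the integrand equals $\sum_i\E\langle\nabla_iD\,\nabla_iD'\rangle$, provided that the primed objects are driven by a Brownian motion that agrees with $X$ up to time $t$ and has independent increments afterwards. The quantity $\langle\nabla_iD\,\nabla_iD'\rangle$ is a linear combination of terms
\[
\big\langle(G^\varepsilon-G)\,\Gamma_1\,(G'^\varepsilon-G')\,\Gamma_2^*\big\rangle,
\]
where $\Gamma_1,\Gamma_2$ are matrix units. The middle factor on the right of \eqref{eq:Gy} has norm $\lesssim\delta^2/\varepsilon$. By \eqref{eq:GQG}, each term is therefore $\lesssim(\delta/\varepsilon)^2\max\cJ_{t_1}$, the maximum being over matrix units $Q$.

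Case 1 of Proposition \ref{prop:overlap}, started at time $0$, gives $\E\cJ_t\lesssim1$. After time $t$ there is no cross variation, so \eqref{eq:dJ} holds without the term $u^2$, and $\E\cJ_{t_1}\lesssim1$. Hence, for every good pair $(z,w)$,
\begin{equation}\label{eq:late}
|\E\bar D_z\bar D_w|\lesssim N^{0.04-0.25}=N^{-0.21}.
\end{equation}

Finally, Proposition \ref{prop:apriori}, \eqref{eq:varM} and \eqref{eq:three} give $\int_{\Omega_N}\Var D_z\,d^2z\le N^\beta$ for every $\beta>0$ and large $N$. By Cauchy--Schwarz, the integral of $|\E\bar D_z\bar D_w|$ over the pairs that are not good is at most $C\Lambda^{-c/2}N^\beta$. This tends to $0$ if $\beta$ is small. Together with \eqref{eq:early} and \eqref{eq:late}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Point 2]
By Proposition \ref{prop:apriori}, the points of $\bbD\setminus\Omega_N$ contribute to \eqref{eq:girko} a random variable of variance at most $C\Lambda^{-c}N^\beta$, which tends to $0$ for small $\beta$. By \eqref{eq:three} and Proposition \ref{prop:remainder},
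\[
\cN(f)-\E\cN(f)-\cM\longrightarrow0\ \text{ in }L^2,\qquad\text{where }\cM=\frac1{4\pi}\int_{\Omega_N}\Delta f(z)\,\cM_z\,d^2z .
\]
The variable $\cM$ is the terminal value of a continuous martingale. Each eigenvalue $\lambda$ of $\cT$ has $|\lambda|\le1$, so $|1-\lambda|/2\le|1-t_1\lambda|\le2$. By Point 1, dominated convergence and \eqref{eq:bracket}, the total quadratic variation of this martingale converges in $L^1$ to $\cV_P(f)$. The martingale central limit theorem gives convergence of $\cM$ to a centered Gaussian of variance $\cV_P(f)$, and the It\^o isometry gives $\Var\cM\to\cV_P(f)$.
\end{proof}

\subsection{The Kernel for $X_0+\sqrt tZ$}

We end by proving \eqref{eq:example}. The blocks of $Z$ are independent Ginibre matrices, so the coefficients of the GUE variables span $M_r(\C)$. Thus there is a single factor, namely $1-(z-X_0)^{-1}\sqrt tZ$. A congruence by $(z-y)\oplus1$ preserves the type of a solution and changes $K$ by a similarity. So we may work with $z-X_0-\sqrt tZ$, for which
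\[
A_0=\begin{pmatrix}0&z-y\\(z-y)^*&0\end{pmatrix},\qquad\cS[\Gamma]=\frac tr\begin{pmatrix}\Tr\Gamma_{22}&0\\0&\Tr\Gamma_{11}\end{pmatrix}.
\]
By \eqref{eq:eps0}, a solution of the Dyson equation is
\[
M=\big(A_0+i\sqrt{\varepsilon_0(z)}\big)^{-1}=\frac1{h_z(y)}\begin{pmatrix}-i\sqrt{\varepsilon_0(z)}&z-y\\(z-y)^*&-i\sqrt{\varepsilon_0(z)}\end{pmatrix}.
\]
It is a bulk solution where $\int|z-u|^{-2}d\mu(u)>1/t$, and an exterior solution where this integral is less than $1/t$. The operator $\cT$ factors through $(\Tr\Gamma_{11},\Tr\Gamma_{22})$, on which it acts by the matrix $\left(\begin{smallmatrix}\alpha&\gamma\\\gamma&\bar\alpha\end{smallmatrix}\right)$ with
\[
\alpha=t\int\frac{(z-u)\overline{(w-u)}}{h_z(u)h_w(u)}\,d\mu(u),\qquad\gamma=t\sqrt{\varepsilon_0(z)\varepsilon_0(w)}\int\frac{d\mu(u)}{h_z(u)h_w(u)} .
\]
Hence $\det(1-\cT)=|1-\alpha|^2-\gamma^2$. This is nonnegative because the eigenvalues of $\cT$ lie in the closed unit disk, and \eqref{eq:example} follows.

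\end{document}
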